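\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\Cox}{\operatorname{Cox}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\code}{\mathsf{code}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\fin}{\mathsf{fin}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\run}{\mathsf{run}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fA}{\mathfrak{A}}
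\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fG}{\mathfrak{G}}

\title{Every Mal'tsev CSP Is a Finite Group CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Feder and Vardi identified two sources of tractability for constraint satisfaction problems (CSPs): local consistency, and cosets in finite groups. The second was later subsumed by the class of templates with a Mal'tsev polymorphism, many of which carry no compatible group structure. We show that this generalization contains no new problems. Every finite structure with a Mal'tsev polymorphism is a retract of a coset structure over a finite group, so the two have the same CSP.

\smallskip
Our starting point is the Catalan polymorphisms of Brakensiek, Guruswami, Jansen, Lagerkvist and Wahlstr\"om, which yield such a retraction from an \emph{infinite} group. We prove that on a finite domain, Catalan polymorphisms can be chosen so that a single finite automaton evaluates all of them. The syntactic monoid of this automaton is the required group.

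\smallskip
Catalan polymorphisms also reveal the limits of group theory. We give a tractable CSP on three elements that has no local consistency reduction to any Mal'tsev CSP, finite or infinite. Thus the Dalmau--Opr\v{s}al conjecture, refuted by Lichter and Pago, cannot be repaired by replacing the integers with other groups.
\end{abstract}

\tableofcontents

\section{Introduction}

In their foundational study of constraint satisfaction problems (CSPs), Feder and Vardi~\cite{FV98} isolated two reasons why a template $\fA$ can make $\CSP(\fA)$ tractable. One is local consistency, or equivalently Datalog. The other is group theory. If the domain is a finite group $G$ and each nonempty relation is a coset of a subgroup of a power of $G$, then permutation group algorithms solve the problem in polynomial time. We call such a template a \emph{coset structure}.

Cosets are the nonempty relations preserved by $\varphi(x,y,z)=xy^{-1}z$. This operation satisfies the \emph{Mal'tsev identities}
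\[
\varphi(x,x,y)=\varphi(y,x,x)=y .
\]
Bulatov~\cite{Bul02} proved that any polymorphism satisfying these identities guarantees tractability, and Bulatov and Dalmau~\cite{BD06} found a simple algorithm. The resulting class includes the near-subgroup problems of Feder and Vardi~\cite{Fed05}. It was a major step toward the dichotomy theorem~\cite{Bul17,Zhu20}, and it remains a central test case for finer classifications~\cite{BM25}.

As structures, Mal'tsev templates are more general than coset structures~\cite{BM25,BW26}. For instance, a two-element subset of a three-element domain is preserved by a Mal'tsev operation but is never a coset. However, homomorphically equivalent structures have the same CSP, even when their domains are very different. The comparison that matters for complexity is therefore the following.
\begin{quote}
\textbf{Question 1.} Is every finite Mal'tsev structure homomorphically equivalent to a coset structure over a finite group?
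\end{quote}

One can also run the two algorithms of Feder and Vardi in sequence. Dalmau and Opr\v{s}al~\cite{DO24} formalized this by \emph{$k$-consistency reductions}, which capture the reductions definable in Datalog with disjoint unions. They conjectured that every CSP on the tractable side of the dichotomy reduces in this way to linear equations over $\Z$. Lichter and Pago~\cite{LP25} refuted the conjecture. Their counterexample is itself a Mal'tsev CSP, so it leaves open the natural repair.
\begin{quote}
\textbf{Question 2.} Does every tractable CSP have a $k$-consistency reduction to the CSP of some coset structure, or at least of some Mal'tsev structure?
\end{quote}

We answer both questions, to which we know of no earlier answer. Our tool comes from the work of Brakensiek, Guruswami, Jansen, Lagerkvist and Wahlstr\"om~\cite{BGJLW} on CSP non-redundancy. They showed that any Mal'tsev operation generates \emph{Catalan polymorphisms} $\psi_1,\psi_3,\psi_5,\dots$, in which two equal adjacent arguments always cancel:
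\begin{equation}\label{eq:catalan}
\psi_{m+2}(x_1,\dots,x_i,y,y,x_{i+1},\dots,x_m)=\psi_m(x_1,\dots,x_m).
\end{equation}
Thus an arbitrary Mal'tsev operation can imitate the alternating product of a group.

\subsection{Our Contributions}

\subsubsection{Mal'tsev Structures and Finite Groups}

A structure $\fA$ is a \emph{retract} of $\fG$ if there are homomorphisms $\iota:\fA\to\fG$ and $\rho:\fG\to\fA$ with $\rho\circ\iota=\mathrm{id}$. In this case $\CSP(\fA)$ and $\CSP(\fG)$ have the same yes-instances. Our main result answers Question~1 affirmatively.

\begin{theorem}[Retraction from a finite group]\label{thm:retract}
Let $\varphi$ be a Mal'tsev operation on a finite set $D$. There are a finite group $G$ and maps $\iota:D\to G$ and $\rho:G\to D$, with $\rho\circ\iota=\mathrm{id}$, that have the following property. For every nonempty relation $R\subseteq D^r$ preserved by $\varphi$, the map $\rho$ sends the smallest coset containing $\iota(R)$ onto $R$.

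Consequently, a finite structure has a Mal'tsev polymorphism if and only if it is a retract of a finite coset structure.
\end{theorem}

One group serves all relations preserved by $\varphi$, of every arity. No reduction is involved, so any complexity or definability upper bound for finite coset CSPs holds verbatim for Mal'tsev CSPs. In particular, the algorithm in~\cite{FV98} already solves all of them. Bodirsky and Moorhead~\cite{BM25} highlight the parallel and descriptive complexity of Mal'tsev CSPs, and Deli\'c and Syed~\cite{DS26} have since announced a parallel algorithm. Theorem~\ref{thm:retract} shows that all such questions are questions about groups.

The closest earlier result is the Catalan theorem of~\cite{BGJLW}, which gives the same statement with an infinite Coxeter group in place of $G$. In topology, Sipacheva~\cite{Sip91} proved the analogous fact that compact Mal'tsev spaces are retracts of topological groups; see also~\cite{GRS97}. The application in~\cite{BGJLW}, continued in~\cite{BGP26}, is to \emph{embeddings} of relations. An embedding alone does not preserve the CSP: 1-in-3-SAT embeds into linear equations modulo $3$. Classifications that do preserve the complexity of the CSP are known for conservative Mal'tsev structures~\cite{BM25} and for three-element domains~\cite{FKRV25}.

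We deduce Theorem~\ref{thm:retract} from a finite-state form of the Catalan theorem.

\begin{theorem}[Regular Catalan polymorphisms]\label{thm:regular}
Every Mal'tsev operation on a finite set $D$ generates operations $\psi_1,\psi_3,\dots$ that satisfy \eqref{eq:catalan} and for which the map $a_1\cdots a_m\mapsto\psi_m(a_1,\dots,a_m)$ is computed by one finite automaton.
\end{theorem}

\subsubsection{The Limits of Local Consistency with Groups}

The answer to Question~2 is negative, even if infinite targets are allowed.

\begin{theorem}[No consistency reduction to Mal'tsev CSPs]\label{thm:lower}
There is a three-element structure $\fE$ such that $\CSP(\fE)$ is solvable in polynomial time and the following holds. For every $k$, some unsatisfiable instance of $\CSP(\fE)$ is mapped to a satisfiable instance by the $k$-consistency reduction to $\fB$, for every finite or infinite structure $\fB$ with a Mal'tsev polymorphism.
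\end{theorem}

Taking $\fB$ to be linear equations over $\Z$ recovers the refutation in~\cite{LP25}.

\subsection{Technical Highlights}

\paragraph{Keeping regularity while gaining cancellation.}
The Catalan terms of~\cite{BGJLW} cancel, but their recursive definition has no evident finite-state evaluation. The terms $\varphi(\cdots\varphi(\varphi(x_1,x_2,x_3),x_4,x_5)\cdots)$ are finite-state, but they need not cancel. We start with a finite-state family and enforce cancellation on larger and larger quotients of subalgebras. Every correction is made by terms, and remains finite-state on the \emph{whole} algebra. This is what allows the next correction to be made.

\paragraph{Abelian layers.}
The obstacle to cancellation is that reading a letter may destroy information in the automaton. Linear combinations of words remove this obstacle. If $x^\omega$ is idempotent, then $x^{\omega+1}+1-x^\omega$ is invertible, and it equals $x$ in any group where $x^2=1$, provided $\omega$ is even. We replace the letters of a word alternately by these units and their inverses. The result cancels exactly, and differs from the original word by differences of equivalent words. In an Abelian layer, $\varphi$ can add up these differences.

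\paragraph{Non-Abelian layers.}
Here terms are expressive enough to simulate any automaton, and the main constraint is that they commute with automorphisms. We break the symmetry by recording how often a word crosses each edge of a Cayley graph.

\paragraph{The lower bound.}
By the Catalan theorem, a solution in a Coxeter group fools all Mal'tsev targets at once. We build such a solution for a long chain of implications. Each implication is hidden from local consistency inside a system of linear equations.

\subsection*{Organization}

Section~\ref{sec:prelim} collects definitions and the results we cite. Section~\ref{sec:regular} proves Theorems~\ref{thm:regular} and~\ref{thm:retract}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Words and Catalan Polymorphisms}

A \emph{polymorphism} of a structure is an operation that preserves its relations when applied coordinatewise. All our algebras have a single operation $\varphi$, which is Mal'tsev. Since $\varphi(x,x,x)=x$, every term is idempotent.

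For words over an alphabet $X$, write $u\sim v$ if $v$ is obtained from $u$ by inserting and deleting factors $xx$ with $x\in X$. The classes form the Coxeter group $\Cox(X)$, in which the inverse of $u$ is its reversal $u^{\rev}$. Each word is equivalent to a unique word with no factor $xx$, its \emph{reduced form}, which is reached by deletions alone. A word is \emph{odd} if its length is odd. A function on words is \emph{Catalan} if it takes equal values on equivalent words.

\begin{definition}
A \emph{family} is a sequence $t=(t_1,t_3,\dots)$, where $t_m$ is a term in $x_1,\dots,x_m$. For an odd word $u=b_1\cdots b_m$ over an algebra $\bB$, we write $t(u):=t_m(b_1,\dots,b_m)$. The family is \emph{Catalan on $\bB$} if this function is Catalan.
\end{definition}

This restates \eqref{eq:catalan}, so the theorem we build on reads as follows.

\begin{theorem}[{\cite[Section 6.1]{BGJLW}}]\label{thm:catalan}
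For every finite or infinite Mal'tsev algebra, some family is Catalan on it.
\end{theorem}

\subsection{Regular Functions}

Let $X$ be finite. A function $f$ from $X^*$ to a finite set is \emph{regular} if $f(u)$ is determined by $\eta(u)$ for some homomorphism $\eta$ from $X^*$ to a finite monoid. Equivalently, $f$ is computed by a deterministic finite automaton, reading in either direction. A function determined by finitely many regular functions is regular. We extend functions on odd words by a dummy value on even words.

The \emph{syntactic monoid} of $f$ is the quotient of $X^*$ that identifies $u$ and $v$ when $f(wuw')=f(wvw')$ for all $w,w'$. It is finite if $f$ is regular. If $f$ is Catalan, then $xx$ is identified with the empty word. Hence \emph{the syntactic monoid of a regular Catalan function is a finite group}, in which every letter is its own inverse.

\subsection{Commutators}

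We use two standard facts about the commutator $[\beta,\beta']$ of congruences in Mal'tsev algebras. We write $0$ for the equality congruence, and call $\mu$ \emph{Abelian} if $[\mu,\mu]=0$.

\begin{fact}[{\cite[Chapters 4 and 5]{FM87}}]\label{fact:comm}
\leavevmode
\begin{enumerate}
\item[(a)] The commutator is monotone, and $[\beta,\beta']\subseteq\beta\cap\beta'$. A surjective homomorphism $f$ maps congruences to congruences, and $f([\beta,\beta'])=[f(\beta),f(\beta')]$.
\item[(b)] If $\mu$ is Abelian, then each $\mu$-class carries an Abelian group structure in which $\varphi(x,y,z)=x-y+z$. The restriction of $\varphi$ to any product of three classes is an affine map.
\end{enumerate}
\end{fact}

An algebra is \emph{subdirectly irreducible} if it has a least nonzero congruence, called its \emph{monolith}. A non-Abelian monolith $\mu$ satisfies $[\mu,\mu]=\mu$.

\section{Catalan Polymorphisms Can Be Made Regular}\label{sec:regular}

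Fix a finite Mal'tsev algebra $\bA=(D,\varphi)$. A \emph{divisor} of $\bA$ is a quotient of a nonempty subalgebra. A family $t$ is \emph{regular} if $u\mapsto t(u)$ is regular on words over $D$. It is then regular on every divisor, since we can lift each letter to a fixed representative in $D$. The work of this section is the following step.

\begin{proposition}\label{prop:step}
Let $\bB$ be a divisor of $\bA$. Let $\cK$ be a finite set of divisors, each of size at most $|B|$ and not isomorphic to $\bB$, that contains every smaller divisor up to isomorphism. If some regular family is Catalan on all members of $\cK$, then some regular family is Catalan on all members of $\cK\cup\{\bB\}$.
\end{proposition}

Let $t$ be the given family. It is Catalan on all proper subalgebras and proper quotients of $\bB$. If $|B|=1$, or if the nonzero congruences of $\bB$ intersect in $0$, then $t$ is already Catalan on $\bB$. We therefore assume that $\bB$ is subdirectly irreducible, with monolith $\mu$.

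Fix a homomorphism $\eta:D^*\to M$ to a finite monoid that determines $t(u)$ and the parity of $|u|$. Choose an even $\omega\ge2$ such that $\eta(a)^\omega$ is idempotent for every $a\in D$. Then
\begin{equation}\label{eq:period}
t(u\,a^{2\omega}\,v)=t(u\,a^{\omega}\,v)
\end{equation}
holds in $\bA$, and hence in every divisor. We let $T$ be the finite monoid of all maps $D\to D$.

\subsection{A Reversible Expansion of Words}

Put $k_+:=\omega+1$ and $k_-:=2\omega-1$, and define
\[
p_{\pm}(x):=x^{k_\pm}+1-x^{\omega}.
\]
We work in the ring $\Z\langle X\rangle$ of integer combinations of words. Let $\sigma_\pm$ send the empty word to $1$, and set $\sigma_\pm(xu):=p_\pm(x)\,\sigma_\mp(u)$ for each letter $x$. We write $\sigma:=\sigma_+$, so that
\[
\sigma(x_1x_2x_3\cdots)=p_+(x_1)\,p_-(x_2)\,p_+(x_3)\cdots.
\]

\begin{lemma}\label{lem:reversible}
Let $\gamma$ map $B$ to an Abelian group. Let $\Lambda_\gamma$ be the additive map on $\Z\langle B\rangle$ that sends each odd word $v$ to $\gamma(t(v))$ and each even word to $0$. Then $u\mapsto\Lambda_\gamma(\sigma(u))$ is Catalan.
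\end{lemma}

\begin{proof}
Since $\omega$ is even, \eqref{eq:period} shows that $\Lambda_\gamma$ vanishes on the two-sided ideal $I$ generated by the elements $b^{2\omega}-b^\omega$, for $b\in B$. We have $k_\pm\ge\omega$ and $k_++k_-=3\omega$. Hence, modulo $I$,
\[
p_+(b)\,p_-(b)=b^{3\omega}+(b^{k_+}+b^{k_-})(1-b^\omega)+(1-b^\omega)^2\equiv b^\omega+0+(1-b^\omega)=1 .
\]
The two factors commute. Deleting $bb$ from a word does not change the parity of any other position. Therefore $\sigma(ubbv)\equiv\sigma(uv)$ modulo $I$.
\end{proof}

Next we write $\sigma(u)-u$ as an ordered sum of differences. For a list $L$ of pairs of words, let $wL$ be the result of prefixing $w$ to every word in $L$. Let $\overline L$ be the result of swapping the two words in every pair. Define $L_\pm$ of the empty word to be the empty list, and define $L_\pm(xu)$ to be the concatenation
\begin{equation}\label{eq:lists}
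x^{k_\pm}L_\mp(u),\qquad L_\mp(u),\qquad x^\omega\,\overline{L_\mp(u)},\qquad (xu,\;x^{k_\pm}u),\qquad (x^\omega u,\;u).
\end{equation}
The recursion never compares letters, so it commutes with substituting letters for letters.

\begin{lemma}\label{lem:lists}
Every pair $(v,v')$ in $L_\pm(u)$ satisfies $v\sim v'$ and uses only letters of $u$. Moreover,
\[
\sigma_\pm(u)=u+\sum_{(v,v')\in L_\pm(u)}(v'-v).
\]
\end{lemma}

\begin{proof}
We use induction on $|u|$. The first assertion holds because $k_\pm$ is odd and $\omega$ is even. For the second, the first three parts of \eqref{eq:lists} contribute $p_\pm(x)(\sigma_\mp(u)-u)$. The last two contribute $p_\pm(x)u-xu$. The total is $\sigma_\pm(xu)-xu$.
\end{proof}

\subsection{The Abelian Case}

Assume that $\mu$ is Abelian. We first record how $\varphi$ transports differences between classes.

\begin{lemma}\label{lem:transport}
For every $\mu$-class $C$ there is a map $\gamma_C:B\to C$, equal to the identity on $C$, such that
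\[
\varphi(e,a,a')=e-\gamma_C(a)+\gamma_C(a')\qquad\text{whenever } e\in C \text{ and } a\mathrel{\mu}a'.
\]
\end{lemma}

\begin{proof}
On $C$ this is Fact~\ref{fact:comm}(b). Let $C'$ be another class. The affine map $\varphi:C\times C'\times C'\to C$ has the form $\gamma_1(e)+\gamma_2(a)+\gamma_3(a')$. Subtracting $\varphi(e,a,a)=e$ gives $\varphi(e,a,a')-e=\gamma_3(a')-\gamma_3(a)$. Define $\gamma_C$ on $C'$ to be $\gamma_3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step} when $\mu$ is Abelian]
For an odd word $u$, start with $e:=t(u)$. Go through the pairs $(v,v')$ of odd words in $L_+(u)$ in order, and update
\[
e\leftarrow\varphi\bigl(e,\,t(v),\,t(v')\bigr).
\]
Let $t'(u)$ be the final value. Applying this procedure to $u=x_1\cdots x_m$ defines a term $t'_m$, so $t'$ is a family.

\paragraph{Cancellation.}
On a member of $\cK$, every pair has $t(v)=t(v')$. The updates do nothing, and $t'=t$.

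On $\bB$, every pair has $t(v)\mathrel{\mu}t(v')$, because $t$ is Catalan on $\bB/\mu$. Let $C$ be the class of $t(u)$. By Lemmas~\ref{lem:transport} and~\ref{lem:lists},
\[
t'(u)=\gamma_C(t(u))+\sum_{\substack{(v,v')\in L_+(u)\\ v,v'\text{ odd}}}\bigl(\gamma_C(t(v'))-\gamma_C(t(v))\bigr)=\Lambda_{\gamma_C}(\sigma(u)).
\]
Equivalent words $u$ give the same class $C$. By Lemma~\ref{lem:reversible}, $t'$ is Catalan on $\bB$.

\paragraph{Regularity.}
Let $L$ be a list of pairs of words over $D$. Its \emph{type} is the function that assigns to each $\tau:M\times M\to T$ the composite, in list order, of the maps $\tau(\eta(v),\eta(v'))$ for $(v,v')\in L$. There are finitely many types.

The type of a concatenation is determined by the types of its parts. The type of $\overline L$ is determined by that of $L$, by swapping the arguments of $\tau$. The type of $wL$ is determined by $\eta(w)$ and the type of $L$, by multiplying both arguments of $\tau$ on the left by $\eta(w)$. By \eqref{eq:lists}, the triple
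\[
\bigl(\eta(u),\ \text{type of }L_+(u),\ \text{type of }L_-(u)\bigr)
\]
can therefore be maintained by a finite automaton reading $u$ from right to left. The update performed for a pair $(v,v')$, which is the identity for even words, is an element of $T$ determined by $(\eta(v),\eta(v'))$. So the triple determines $t'(u)$, and $t'$ is regular.
\end{proof}

\subsection{The Non-Abelian Case}

Now assume that $[\mu,\mu]=\mu$. We first choose the function that the new family should compute on $\bB$, and then realize it by terms. Note that every automorphism of $\bB$ preserves $\mu$.

\subsubsection{Choosing the Target Function}

\begin{lemma}\label{lem:target}
There is a regular Catalan function $h$ from odd words over $B$ to $B$ such that:
\begin{enumerate}
\item[(i)] $h(\alpha u)=\alpha h(u)$ for every $\alpha\in\Aut(\bB)$;
\item[(ii)] $h(u)\mathrel{\mu}t(u)$;
\item[(iii)] $h(u)=t(u)$ if the letters of $u$ do not generate $\bB$.
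\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta_b\in\F_2^B$ be the point mass at $b$, and put $\nu(u):=\Lambda_\delta(\sigma(u))\in\F_2^B$. The function $\nu$ commutes with automorphisms, and it is Catalan by Lemma~\ref{lem:reversible}. It is also regular. Indeed, if $M_B$ is a finite monoid determining $t$ and parity on $\bB$, then an automaton can maintain the parity of $|u|$ and the image of $\sigma(u)$ in the finite ring $\F_2[M_B]$.

Since $t$ is Catalan on $\bB/\mu$ and on proper subalgebras, Lemma~\ref{lem:lists} gives two properties for odd $u$.
\begin{enumerate}
\item[(a)] The image of $\nu(u)$ in $\F_2^{B/\mu}$ is the point mass at the class of $t(u)$.
\item[(b)] If the letters of $u$ do not generate $\bB$, then $\nu(u)=\delta_{t(u)}$.
\end{enumerate}

Let $H$ be the syntactic monoid of $u\mapsto(|u|\bmod2,\ \nu(u))$, and write $\bar u$ for the image of $u$ in $H$. Then $H$ is a finite group, each of its elements is even or odd, and $\Aut(\bB)$ acts on it.

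We now count edge crossings in a Cayley graph, as in the Magnus embedding~\cite{Mag39}. The vertex set is $H$. For each even $g\in H$ and each $b\in B$, there is an edge $(g,b)$ directed from $g$ to $g\bar b$. A word $u$ traces a walk from $1$ to $\bar u$. Reading $b$ at an even vertex $g$, the walk crosses $(g,b)$ forward. Reading $b$ at an odd vertex $g$, it crosses $(g\bar b,b)$ backward. The \emph{flow} of $u$ assigns to each edge the number of forward crossings minus the number of backward crossings, modulo $|B|!$.

Let $\kappa(u)$ consist of $\bar u$ and the flow of $u$. The function $\kappa$ is regular and commutes with automorphisms. It is Catalan because $bb$ crosses one edge in both directions. It also determines $\nu$.

\begin{claim}
If $u$ is odd and $\kappa(u)$ is fixed by a nontrivial automorphism, then $\nu(u)$ is a point mass.
\end{claim}

\begin{proof}
Passing to a power, we may assume that the automorphism $\alpha$ has prime order $p$. Then $p$ divides $|B|!$. Modulo $p$, the net inflow is $-1$ at the vertex $1$, is $+1$ at $\bar u$, and is $0$ elsewhere.

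Let $U$ be the set of vertices connected to $1$ by edges fixed by $\alpha$, ignoring directions. Every vertex of $U$ is fixed by $\alpha$. Sum the net inflow over $U$. A fixed edge meeting $U$ has both ends in $U$ and contributes $0$. At each vertex of $U$, the other edges fall into orbits of size $p$. Within an orbit the edges have the same flow and are all incoming or all outgoing, so the orbit contributes $0$ modulo $p$. The sum is thus $0$, which forces $\bar u\in U$.

Hence $\bar u=\bar v$ for an odd word $v$ whose letters are fixed by $\alpha$. The fixed points of $\alpha$ form a proper subalgebra. By (b), $\nu(u)=\nu(v)=\delta_{t(v)}$.
\end{proof}

We define $h(u)$ as a function of $\kappa(u)$. If $\nu(u)=\delta_b$, let $h(u):=b$. By the claim, $\Aut(\bB)$ acts freely on the remaining values that $\kappa$ takes on odd words. Choose one value from each orbit, assign to it any element of the $\mu$-class specified by (a), and extend equivariantly. Then $h$ is regular and Catalan, and satisfies (i). Properties (ii) and (iii) follow from (a) and (b).
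\end{proof}

\subsubsection{Realizing the Target by Terms}

The next lemma is a standard kind of interpolation result (compare~\cite{HH82}). We include its proof.

\begin{lemma}\label{lem:interp}
Let $g:B^n\to B$ commute with $\Aut(\bB)$. Suppose that $g(b)\mathrel{\mu}b_1$ for all $b\in B^n$, with equality whenever the entries of $b$ do not generate $\bB$. Then some term induces $g$ on $\bB$ and induces the first projection on every member of $\cK$.
\end{lemma}

\begin{proof}
Let $\mathbf F$ be the finite algebra of $n$-ary term operations of $\bA$. Evaluation at a tuple from a divisor is a homomorphism on $\mathbf F$. Choose representatives $b^1,\dots,b^s$ of the $\Aut(\bB)$-orbits of generating $n$-tuples, and let $f_i:\mathbf F\to\bB$ be evaluation at $b^i$. These maps are surjective. Their kernels are distinct, since equal kernels would give an automorphism taking one representative to another.

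Fix $i$. Consider the kernels of all the following evaluations: at $b^j$ for $j\ne i$, at non-generating tuples of $\bB$, and at tuples of members of $\cK$. Each such kernel $\beta$ satisfies $f_i(\beta)\neq0$. Otherwise $\beta\subseteq\ker f_i$, and $|F/\beta|\le|B|$ would force $\beta=\ker f_i$ and $\mathbf F/\beta\cong\bB$. This is impossible in each of the three cases.

Thus $f_i(\beta)\supseteq\mu$ for each of these kernels. This property is closed under intersection, because Fact~\ref{fact:comm}(a) gives
\[
f_i(\beta\cap\beta')\supseteq[f_i(\beta),f_i(\beta')]\supseteq[\mu,\mu]=\mu .
\]
So the intersection $\beta_i$ of all these kernels satisfies $f_i(\beta_i)\supseteq\mu$.

Let $q\in F$ and $c\mathrel{\mu}f_i(q)$. Choose $(r,r')\in\beta_i$ with $f_i(r)=f_i(q)$ and $f_i(r')=c$. Then $\varphi(q,r,r')$ takes the value $c$ at $b^i$, and agrees with $q$ at all the other tuples listed above. Start from $q=x_1$ and make this correction with $c=g(b^i)$, for $i=1,\dots,s$. Terms commute with automorphisms, so the resulting term induces $g$ on all of $B^n$.
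\end{proof}

We use the lemma to simulate an automaton by terms, in the spirit of Maurer and Rhodes~\cite{MR65}.

\begin{proof}[Proof of Proposition~\ref{prop:step} when $\mu$ is non-Abelian]
Take an automaton computing $h$ from left to right. Let $Q$ be its set of states, $q_0$ its initial state, $q\cdot x$ its transitions, and $\out:Q\to B$ its output map. Put $s:=|B|$, and choose $\ell\ge1$ with $2^\ell\ge|Q|$. For each $e\in B$ whose $\mu$-class $[e]$ has at least two elements, fix an injection $\code_e:Q\to[e]^\ell$ with $\code_e(q_0)=(e,\dots,e)$.

The group $\Aut(\bB)$ acts freely on the generating tuples $y\in B^s$. Let $Y$ be a set of orbit representatives. We define $\nxt(e,y,r,x)\in B^\ell$ and $\fin(e,y,r)\in B$, for $e,x\in B$, $y\in B^s$ and $r\in B^\ell$. If $y\in Y$, $|[e]|\ge2$ and $r=\code_e(q)$, set
\[
\nxt(e,y,r,x):=\code_e(q\cdot x),\qquad
\fin(e,y,r):=\begin{cases}\out(q)&\text{if }\out(q)\mathrel{\mu}e,\\ e&\text{otherwise.}\end{cases}
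\]
In all other cases with $y\in Y$, and whenever $y$ does not generate $\bB$, set $\nxt:=(e,\dots,e)$ and $\fin:=e$. Extend to the remaining $y$ equivariantly. Lemma~\ref{lem:interp} applies to $\fin$ and to each coordinate of $\nxt$. From now on these symbols denote the terms it provides.

Define the term $\run(e,y;u)$ as follows. Start with $r:=(e,\dots,e)$, update $r\leftarrow\nxt(e,y,r,x)$ for each letter $x$ of $u$ in order, and return $\fin(e,y,r)$. On members of $\cK$ it equals $e$. On $\bB$, if $u$ is odd and $e\mathrel{\mu}h(u)$, then
\begin{equation}\label{eq:run}
\run(e,y;u)=\begin{cases}h(u)&\text{if $y$ generates $\bB$,}\\ e&\text{otherwise.}\end{cases}
\end{equation}
For $y\in Y$ this holds by construction when $|[e]|\ge2$, and trivially when $[e]=\{e\}$. For other generating $y$ it follows from Lemma~\ref{lem:target}(i).

We can now define $t'$. Given $u=x_1\cdots x_m$, start with $e:=t(u)$. For each $(i_1,\dots,i_s)\in\{1,\dots,m\}^s$ in lexicographic order, update
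\[
e\leftarrow\run\bigl(e,(x_{i_1},\dots,x_{i_s});u\bigr).
\]
Let $t'(u)$ be the final value.

\paragraph{Cancellation.}
On members of $\cK$ we have $t'=t$. On $\bB$, Lemma~\ref{lem:target}(ii) and \eqref{eq:run} show that $e$ stays in the class of $h(u)$. If the letters of $u$ generate $\bB$, then some $s$-tuple of them does. At that step $e$ becomes $h(u)$, and it never changes afterwards. Otherwise $e$ remains $t(u)$, which equals $h(u)$ by Lemma~\ref{lem:target}(iii). So $t'=h$ on $\bB$, and $h$ is Catalan.

\paragraph{Regularity.}
Over $\bA$, reading $u$ transforms the finite set of triples $(e,y,r)$, and this action is a monoid homomorphism. Hence the map $\tau_s:D^s\to T$ given by $\tau_s(y):=\run(\,\cdot\,,y;u)$ is a regular function of $u$.

Let $\lambda_u$ assign to each $\tau:D\to T$ the composite of $\tau(x_1),\dots,\tau(x_m)$. Then $u\mapsto\lambda_u$ is a homomorphism to a finite monoid, so it is regular too. For $j=s,\dots,1$, put
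\[
\tau_{j-1}(y_1,\dots,y_{j-1}):=\lambda_u\bigl(\tau_j(y_1,\dots,y_{j-1},\,\cdot\,)\bigr).
\]
This performs the nested loops from the inside out, so $t'(u)=\tau_0(t(u))$. Thus $t'(u)$ is determined by the three regular functions $t(u)$, $\tau_s$ and $\lambda_u$.
\end{proof}

\subsection{From Automata to Finite Groups}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
List the divisors of $\bA$, up to isomorphism, in order of nondecreasing size. The family $t_m:=x_1$ is regular. Apply Proposition~\ref{prop:step} to each divisor in turn, with $\cK$ the set of earlier ones. The last divisor is $\bA$, so we obtain a regular family $\psi$ that is Catalan on $\bA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
Let $G$ be the syntactic monoid of $\psi$. It is a finite group. Let $\iota(a)$ be the image of the letter $a$, so that $\iota(a)^2=1$. For odd $m$, define
\[
\rho\bigl(\iota(a_1)\cdots\iota(a_m)\bigr):=\psi_m(a_1,\dots,a_m),
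\]
and define $\rho$ arbitrarily on the other elements. This is well defined by the choice of $G$, and $\rho\circ\iota=\mathrm{id}$ by idempotence.

Let $R\neq\emptyset$ be preserved by $\varphi$. The smallest coset $\widehat R$ containing $\iota(R)$ is the closure of $\iota(R)$ under $xy^{-1}z$. It consists of the products $\iota(a^1)\cdots\iota(a^m)$ with $m$ odd and $a^1,\dots,a^m\in R$. The map $\rho$ sends such a product to $\psi_m(a^1,\dots,a^m)$, which lies in $R$ because $\psi_m$ is a term. Hence $\rho(\widehat R)=R$.

A finite structure with polymorphism $\varphi$ is therefore a retract of the coset structure on $G$ with the relations $\widehat R$, where empty relations stay empty. Conversely, if $\iota$ and $\rho$ exhibit a structure as a retract of a coset structure, then $\rho(\iota(x)\iota(y)^{-1}\iota(z))$ is a Mal'tsev polymorphism of it.
\end{proof}

The same maps transfer identities. A \emph{minor condition} is a system of identities with exactly one function symbol on each side. Such conditions govern gadget reductions between CSPs~\cite{BOP18}.

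\begin{corollary}
A minor condition is satisfied by terms of every finite Mal'tsev algebra if and only if it is satisfied by terms of $(G,\,xy^{-1}z)$ for every finite group $G$.
\end{corollary}

\begin{proof}
One direction is immediate. For the other, take $G,\iota,\rho$ as above. Send each term operation $f$ of $(G,xy^{-1}z)$ to $\rho(f(\iota(x_1),\dots,\iota(x_n)))$. Since $f$ is an alternating product of an odd number of its variables, the image is some $\psi_m$ applied to those variables. This map commutes with identifying, permuting and adding variables, so it preserves minor conditions.
\end{proof}

\section{Local Consistency and Groups Do Not Suffice}\label{sec:lower}

We recall the reduction of~\cite{DO24}. Consider an instance of $\CSP(\fA)$. A \emph{$k$-consistent system} assigns to each set $K$ of at most $k$ variables a set $F_K$ of assignments to $K$, subject to two requirements. Each member of $F_K$ satisfies all constraints whose variables lie in $K$, and $F_{K'}=\{s|_{K'}:s\in F_K\}$ whenever $K'\subseteq K$. A union of such systems is again one, so there is a largest.

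The \emph{$k$-consistency reduction to $\fB$} computes the largest system $(F_K)$ and glues the powers $\fB^{F_K}$ along the restriction maps. Its output is satisfiable exactly when there are polymorphisms $f_K:B^{F_K}\to B$ of $\fB$ such that
\begin{equation}\label{eq:minor}
f_K\bigl((b_{s|_{K'}})_{s\in F_K}\bigr)=f_{K'}(b)\qquad\text{for all }K'\subseteq K\text{ and }b\in B^{F_{K'}}.
\end{equation}

\subsection{Defining the Template}

The structure $\fE$ has domain $\{0,1,\infty\}$. Its relations are the unary relations $\{\infty\}$ and $\{0,1\}$, together with the following relation for each $c\in\{0,1\}$:
\[
P_c:=\{(z,\infty,\infty,\infty)\}\ \cup\ \bigl\{(z,y_1,y_2,y_3):y\in\{0,1\}^3,\ \ z=\infty\Rightarrow y_1+y_2+y_3\equiv c\!\!\pmod 2\bigr\}.
\]
Here $z$ ranges over the whole domain. It acts as a switch that activates the equation.

\begin{lemma}\label{lem:tractable}
$\CSP(\fE)$ is solvable in polynomial time.
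\end{lemma}

\begin{proof}
Partition the variables into the components obtained by linking the last three variables of every $P_c$-constraint. In a solution, each component is entirely $\infty$ or entirely Boolean. Mark the components containing a variable constrained to $\{\infty\}$. Call an equation active if its switch lies in a marked component. As long as the active equations on some unmarked component are unsolvable, mark that component.

By induction, every solution is $\infty$ on all marked components. So we reject if a marked variable is constrained to $\{0,1\}$. Otherwise, we obtain a solution by assigning $\infty$ to the marked components and solving the active equations on the others.
\end{proof}

\subsection{Hiding a Violated Implication}

A \emph{pattern} is a vector $a\in\{\infty,0\}^n$ with $a_1=\infty$ and $a_n=0$. It has a \emph{break} at $i$ if $(a_{i-1},a_i)=(\infty,0)$. The break lies \emph{inside} a set $J$ if $i-1,i\in J$. Every pattern has a break, but we can make breaks cancel in all small views. The following is a non-commutative counterpart of the Nullstellensatz degree bound for the induction principle, due to Buss and Pitassi~\cite{BP98}. For a word $W$ of vectors, $W|_J$ denotes the word obtained by restricting each letter to $J$.

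\begin{lemma}\label{lem:word}
For each $j\ge1$ there is an odd word $W_j$, whose letters are patterns of length $2^j$, with the following property. If $|J|\le j$, then no letter of the reduced form of $W_j|_J$ has a break inside $J$.
\end{lemma}

\begin{proof}
Let $U=u_1\cdots u_m$ and $V=v_1\cdots v_{m'}$ be odd words. Define $U\otimes V$ as the concatenation of $m$ segments, where segment $i$ is $(u_i,v_1)\cdots(u_i,v_{m'})$, reversed when $i$ is even. Equal adjacent letters of $V$ cancel within every segment. Equal adjacent letters of $U$ make two adjacent segments cancel. So the class of $U\otimes V$ depends only on the classes of $U$ and $V$. Its two projections are equivalent to $U$ and to $V$.

Let $W_1$ be the single letter $(\infty,0)$. Given $W=W_j$, let $\mathbf 0$ and $\boldsymbol\infty$ be the one-letter words formed by the constant vectors of length $2^j$. Define
\[
W_{j+1}:=(W\otimes\mathbf 0)\;(W\otimes W)^{\rev}\;(\boldsymbol\infty\otimes W).
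\]
This word is odd and its letters are patterns. None of them has a break between the two halves, where the entries are $(0,0)$, $(0,\infty)$ or $(\infty,\infty)$.

Let $|J|\le j+1$. If $J$ lies in the first half, then $W_{j+1}|_J\sim(W\,W^{\rev}\,\boldsymbol\infty)|_J\sim\boldsymbol\infty|_J$. If $J$ lies in the second half, then $W_{j+1}|_J\sim(\mathbf 0\,W^{\rev}\,W)|_J\sim\mathbf 0|_J$. In both cases there is no break.

Otherwise, $J$ has at most $j$ elements in each half. In all three factors of $W_{j+1}|_J$, replace the restrictions of $W$ by their reduced forms. By induction, the resulting equivalent word has no letter with a break inside $J$. The same is then true of its reduced form.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Fix $k$. Linear equations modulo $2$ have unbounded width~\cite{FV98,ABD09}. That is, some unsatisfiable set $\Sigma$ of equations $y_1+y_2+y_3\equiv c$ has a $k$-consistent system $(S_K)$ with all $S_K$ nonempty. Passing to a minimal unsatisfiable subset, and discarding unused variables, we may assume that $\Sigma$ is connected.

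\paragraph{The instance.}
Let $n:=2^{2k}$. Take $n$ disjoint copies of the variables of $\Sigma$, called \emph{blocks}, and pick a variable $z_i$ in block $i$. Constrain all variables of block $1$ to $\{\infty\}$, and constrain $z_n$ to $\{0,1\}$. For each $i\ge2$ and each equation $y_1+y_2+y_3\equiv c$ of $\Sigma$, impose $P_c(z_{i-1},y_1,y_2,y_3)$ on the copies of $y_1,y_2,y_3$ in block $i$.

In a solution, each block would be entirely $\infty$ or entirely Boolean. If $z_{i-1}=\infty$, then block $i$ cannot be Boolean, so $z_i=\infty$. This gives $z_n=\infty$, so the instance is unsatisfiable.

\paragraph{A consistent system.}
Let $F'_K$ consist of the assignments to $K$ that arise from some pattern $a$ of length $n$ as follows. If $a$ has no break at $i$, the variables of $K$ in block $i$ all receive $a_i$. If $a$ has a break at $i$, they receive a partial assignment from the system $(S_K)$.

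These assignments satisfy the unary constraints. Consider a $P_c$-constraint of block $i$ whose variables lie in $K$. If $a_i=\infty$, its last three entries are $\infty$. If $a_{i-1}=a_i=0$, all its entries are Boolean. At a break, its equation holds. So the constraint is satisfied in every case. Restriction and extension can be carried out block by block, keeping $a$ fixed. Hence $(F'_K)$ is $k$-consistent, and $F'_K\subseteq F_K$ for the largest system $(F_K)$.

\paragraph{A solution in the Coxeter group.}
For a pattern $a$, let $s_a$ assign $a_i$ to every variable of block $i$. Let $Z$ be the word obtained from $W_{2k}$ by replacing each letter $a$ with $s_a$.

Given $K$, let $J$ contain $i$ and (when $i\geq 2$) $i-1$, for each block $i$ that meets $K$. Then $|J|\le2k$, and $s_a|_K$ depends only on $a|_J$. If $a$ has no break inside $J$, then $s_a|_K\in F'_K$. By Lemma~\ref{lem:word}, $Z|_K$ is therefore equivalent to a word over $F_K$. So its reduced form $s_1\cdots s_m$ is an odd word over $F_K$.

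\paragraph{Applying Catalan polymorphisms.}
Let $\fB$ have a Mal'tsev polymorphism, and let $\psi$ be given by Theorem~\ref{thm:catalan}. Define
\[
f_K(b):=\psi_m(b_{s_1},\dots,b_{s_m})\qquad\text{for }b\in B^{F_K}.
\]
This is a polymorphism of $\fB$. For $K'\subseteq K$, the word $s_1|_{K'}\cdots s_m|_{K'}$ is equivalent to the reduced form of $Z|_{K'}$. Since $\psi$ is Catalan, \eqref{eq:minor} follows. Thus the output of the reduction is satisfiable. Together with Lemma~\ref{lem:tractable}, this proves Theorem~\ref{thm:lower}.\qed

\section{Conclusion}\label{sec:concl}

We showed that the coset problems of Feder and Vardi include every finite Mal'tsev CSP, and that preprocessing by local consistency does not extend them to all tractable CSPs. We close with three directions.

\paragraph{The size of the group.}
Each application of Proposition~\ref{prop:step} enlarges the automaton by several exponentials, so our group is enormous. Is there a bound on $|G|$ that is elementary in $|D|$?

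\paragraph{The structure of the group.}
We have no control over the composition factors of $G$. Can $G$ always be chosen solvable? For which Mal'tsev operations can it be chosen nilpotent?

\paragraph{Consistency reductions to groups.}
The algorithm for $\fE$ alternates between linear algebra and propagation an unbounded number of times. Which polymorphism identities characterize the CSPs that do have a consistency reduction to a coset CSP?

\end{document}
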